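# The competitive ratio of sorting with priced information is Θ̃(√n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai (STOC 2000) asked how well one can sort when each comparison has its own price. The benchmark is the cheapest proof of the sorted order. For arbitrary prices, the known bounds on the competitive ratio were Ω(log n) and O(n). We determine the randomized ratio up to logarithmic factors: it is O(√n log⁸ n) and Ω(√n / log³ n).

## 1. Introduction

A set V of n elements has a hidden order x₁ ≺ … ≺ xₙ. Comparing u with v costs a known price p(u,v) ∈ [0,∞]. The cheapest proof of the order costs

$$\mathrm{OPT}=\sum_{i<n}p(x_i,x_{i+1}),$$

which is assumed finite. An algorithm is *ρ-competitive* if its expected cost is at most ρ·OPT for all prices and all orders. Only comparisons are charged.

### Previous results

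The problem was posed in [1].

- For arbitrary prices, the best ratio I know of is O(n), due to Gupta and Kumar [2].
- The best lower bound I know of is Ω(log n), from unit prices. The Ω(n) bound of [2] for finding the maximum uses a different benchmark and does not apply to sorting [3, 4].
- Goswami and Jacob [3] obtained Õ(n^{3/4}) for prices in {0,1,n,∞}. Jiang, Wang, Zhang and Zhang [4] obtained Õ(n^{1−1/(2W)}) for W distinct prices. They also obtained O(w·polylog n) when a partition into w sorted chains is given.
- Polylogarithmic ratios are known for special prices, including metric [5] and bichromatic [6] ones.
- Prices in {1,∞} give *generalized sorting*. After [7, 8, 9], Khanna, Putterman and Song reached O(n log⁴ n) comparisons (as reported in [10]), and [10] reached O(n log n).

### New results

**Theorem 1.** There is a randomized, always correct, O(√n log⁸ n)-competitive sorting algorithm for arbitrary prices.

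**Theorem 2.** For every large n there are prices and a distribution on orders, each order having OPT = O(√n), with the following property. Every randomized algorithm that outputs x₁ with probability at least 1/2 has expected cost Ω(n/log³ n). Hence every sorting algorithm has competitive ratio Ω(√n/log³ n).

So a sublinear ratio is possible, a polylogarithmic ratio is not, and the correct exponent is 1/2.

### Ideas and credit

Yuster [11] extends a theorem of Fox, Kwan and Sudakov [12] from tournaments to digraphs with missing edges. His key step replaces completeness by a cover with few directed paths. When that does not suffice, he uses a sequence of pivots to confine each vertex to a range of "allowed bins".

Our algorithm uses bins like his, with unaffordable comparisons as the missing edges. If the candidates for the initial segment of the order are covered by O(√n) paths, we make progress by searching those paths. Otherwise, pivots and bins make progress on about √n elements at once.

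The random witnesses in Section 3 adapt the certificates of Lu, Ren, Sun and Zhang [13]. Lemma 3 is in the spirit of the Kleitman–Winston container method. It may overlap with the prediction methods of Khanna, Putterman and Song and of [10], whose full texts I could not consult. All proofs below are self-contained.

Throughout, n is large, k = ⌈√n⌉ and ℓ = ⌈log₂ n⌉.

## 2. Refinement by pivots

**Lemma 3.** Let S ⊆ V with |S| ≤ 2k, and let E ⊆ V×S be a set of pairs of distinct elements. Call (u,s) ∈ E *positive* if u ≺ s, and let w be the unknown number of positive pairs. There is a randomized procedure that compares only pairs of E and satisfies the following in expectation:

- it makes O((n+w)ℓ⁶) comparisons;
- it leaves at most k/(4ℓ) positive pairs uncompared.

**Proof.** Put T₁ = 128ℓ² and T₂ = 16ℓ²T₁. A *pass* starts with the lists L(u) = {s : (u,s) ∈ E} and the bound Δ = 2^ℓ on their sizes. While Δ > T₂, it performs the following step, where θᵢ = Tᵢ/Δ.

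1. Compare each listed pair independently with probability θ₁. Call u a *pivot* if a sampled pair (u,s) is positive. Compare every pivot with its whole list.
2. For each linear order τ of the pivots, define the bin b_τ(s) to be the τ-first pivot u with s ∈ L(u) and s ≺ u. If there is none, put b_τ(s) = ∞. For a non-pivot u, let L_τ(u) consist of the Δ/2 members of L(u) with τ-latest bins, or all of L(u) if it is smaller. Break ties by a fixed rule. Say that τ *loses* the positive pairs (u,s) with u a non-pivot and s ∈ L(u)∖L_τ(u).
3. Compare each listed pair independently with probability θ₂. Choose the order τ̂ that loses the fewest pairs of this second sample. Give each non-pivot u the list L_τ̂(u), empty the pivots' lists, and halve Δ.

When Δ ≤ T₂, the pass compares all remaining listed pairs. Every positive pair is therefore compared or lost.

Consider one step. Let r_u count the positive pairs in the list of u, and let λ(τ) count the pairs lost by τ.

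*The true order τ\* of the pivots loses little.* The events "u is a pivot" are independent, with probabilities q_u = 1−(1−θ₁)^{r_u}. Let K_u count those s ∈ L(u) with s ≺ u for which no pivot u′ has s ∈ L(u′) and s ≺ u′ ≺ u.

Each s is counted by at most one pivot, and K_u is independent of whether u is a pivot. Thus Σ_u q_u·𝔼K_u ≤ |S|. Since (1−q_u)θ₁r_u ≤ q_u, we get

$$\mathbb E\sum_{u\text{ non-pivot}}r_uK_u\le |S|/\theta_1 .$$

For a non-pivot u, exactly r_u+K_u members of L(u) have their τ\*-bin after u, and these include all the positive ones. So u loses nothing if r_u ≤ Δ/4 and K_u ≤ Δ/4. An element with r_u > Δ/4 is a non-pivot with probability at most e^{−T₁/4}. Therefore

$$\mathbb E\lambda(\tau^*)\le we^{-T_1/4}+4|S|/T_1. \tag{1}$$

*The chosen order is almost as good.* Condition on the first sample, and let there be π pivots. The number Y(τ) of pairs of the second sample lost by τ is binomial, and 𝔼e^{−Y(τ)} ≤ e^{−θ₂λ(τ)/2}. Summing over τ and applying Jensen's inequality gives

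$$\mathbb E\max_\tau\big(\theta_2\lambda(\tau)/2-Y(\tau)\big)\le\ln \pi!\le \pi\ell .$$

Since Y(τ̂) ≤ Y(τ\*), it follows that 𝔼λ(τ̂) ≤ 2λ(τ\*) + 2πℓ/θ₂. Now remove the conditioning and use 𝔼π ≤ θ₁w and (1):

$$\mathbb E\lambda(\hat\tau)\le \frac{16k}{T_1}+2we^{-T_1/4}+\frac{2w\ell T_1}{T_2}\le\frac{k}{8\ell^2}+\frac{w}{4\ell}.$$

The step makes at most n(T₁+T₂)+Δθ₁w = O((n+w)ℓ⁴) comparisons in expectation.

A pass has at most ℓ steps, so it leaves at most k/(8ℓ)+w/4 positive pairs uncompared in expectation. Run 2ℓ passes, each on the pairs that the earlier passes did not compare. The expected number left is at most k/(6ℓ)+n²4^{−2ℓ} ≤ k/(4ℓ). ∎

## 3. Proof of Theorem 1

Assume first that a number B ≥ OPT, B > 0, is given. The *price classes* are the 2ℓ numbers c = B/2^i for 0 ≤ i < 2ℓ. Put Z = Σ_c 1/c.

### 3.1 State and rounds

The algorithm *records* some of the comparisons it makes. Let P be the partial order they generate. Initially we compare and record all pairs of price at most B/n², at cost at most B. We stop when P is total.

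An element v may be *suspended*. It then holds three *witnesses* a, a′, a″ ≺ v, whose comparisons with v were made but not recorded.

The *trunk* T consists of the elements v for which {u : u ≤_P v} is a P-chain with no suspended element. The Hasse diagram of T is a forest rooted at its minimal elements. We regard its roots as siblings. A *head* is an element of T that has a sibling.

Each round has three parts.

1. Choose a class c with probability 1/(cZ).
2. If T has at most 2k leaves, perform a *narrow step* (§3.2). Otherwise perform a *wide step* (§3.3).
3. While some suspended v has its witnesses a and a′ equal or P-comparable, *release* the first such v in a fixed enumeration of V, and record a″ ≺ v.

For accounting purposes, each round is also charged a nominal fee c.

Call v = xᵢ, with i ≥ 2, *open* if x_{i−1} <_P xᵢ does not hold. For such v, let c(v) be the least class that is at least p(x_{i−1},xᵢ). This price exceeds B/n², so

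$$\sum_{v\text{ initially open}}c(v)\le2\,\mathrm{OPT}. \tag{2}$$

**Lemma 4.** At the start of a round, let x_{j+1} be the first open element. Then x₁,…,x_{j+1} ∈ T, and x_{j+1} is a head.

**Proof.** The elements x₁,…,x_j form a P-chain. Any witness of x₁,…,x_{j+1} lies in this chain, so none of these elements is still suspended. Their down-sets are chains, so they lie in T. Finally, x_{j+1} is either a root, and so a sibling of x₁, or a child of some xᵢ with i < j, and so a sibling of x_{i+1}. ∎

### 3.2 The narrow step

Here T and P refer to the start of the step. A forest with at most 2k leaves has at most 4k heads.

Cover T by paths C₁, C₂, … as follows. Repeatedly take a leaf of the remaining forest, and remove the elements for which it is the only remaining leaf at or above them. This gives at most 2k paths. Every descendant of an element of Cᵢ lies in C₁∪…∪Cᵢ.

Call (u,v) *eligible* if u ∈ T, v is a head, u and v are P-incomparable, and p(u,v) ≤ c. Initially no head is *retired*. Process the paths in order.

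On the current path C, choose an eligible pair (u,v) with u ∈ C and v not retired, taking u as low as possible. If there is none, go to the next path. Otherwise compare u with v.

- If v ≺ u, go to the next path.
- If u ≺ v, find by binary search the highest u′ ∈ C such that (u′,v) is eligible and u′ ≺ v. Retire v and continue on C.

All these comparisons are recorded. There are O(kℓ) of them, each of price at most c.

**Lemma 5.** If c ≥ c(x_{j+1}), the narrow step records x_j ≺ x_{j+1}.

**Proof.** By Lemma 4, the pair (x_j,x_{j+1}) is eligible. Let C\* be the path containing x_j. Every u ≺ x_{j+1} satisfies u ≤_P x_j, so it lies on no path earlier than C\*. Thus x_{j+1} is not retired before C\* is reached.

On C\*, as long as x_{j+1} is not retired, the chosen u satisfies u ≤_P x_j. Everything that precedes such a u is already P-below it, so the answer v ≺ u is impossible. Hence x_{j+1} is retired on C\*, and the binary search finds x_j. ∎

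### 3.3 The wide step

The sum of (size − 1) over all sibling classes equals the number of leaves minus one, which is at least 2k. So we can choose k disjoint pairs of siblings. Let S be their union.

Each pair contains an open element. Indeed, a child that is not open is the true successor of its parent, and a root that is not open is x₁.

For any v, define

$$E_c(v)=\{u\ne v: p(u,v)\le c,\ u\not<_P v\},\qquad U_c(v)=\{u\in E_c(v):u\prec v\}.$$

For each v ∈ S, draw k independent uniform elements of V, and compare v with those that lie in E_c(v). If at least three draws lie in U_c(v), suspend v with the first three as its witnesses. None of these comparisons is recorded.

Then apply Lemma 3 to the pairs (u,v) with v ∈ S not suspended and u ∈ E_c(v). Record all the comparisons it makes.

For 0 ≤ q ≤ 1,

$$q\Pr[\mathrm{Bin}(k,q)\le2]=\sum_{i=1}^3\frac{i}{k+1}\Pr[\mathrm{Bin}(k+1,q)=i]\le\frac3k .$$

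Taking q = |U_c(v)|/n shows that Lemma 3 is applied with 𝔼w ≤ 6n. So a wide step makes O(nℓ⁶) comparisons in expectation, each of price at most c.

Write U(v) = U_{c(v)}(v). This set only shrinks over time, and it is nonempty while v is open. Say that an open v ∈ S is *treated* in a wide step if c = c(v) and either v is suspended or all pairs (u,v) with u ∈ U(v) are recorded.

**Lemma 6.** Each v is treated O(ℓ) times in expectation.

**Proof.** Let Xᵢ be |U(v)| just before the i-th treatment of v, or 0 if there is no such treatment. We show that 𝔼X_{i+1} ≤ (3/4)𝔼Xᵢ. This gives Pr[Xᵢ > 0] ≤ n(3/4)^{i−1}, and the lemma follows.

A treatment without suspension empties U(v). So consider one that suspends v, and let U be the current set U(v). Condition on the past, on the fact that v is suspended, and on all present and future random choices other than v's draws in this step. The witnesses a, a′, a″ are then independent and uniform in U.

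Consider the imaginary run in which v is never released. Its sequence of recorded comparisons does not depend on these witnesses, and the real run agrees with it until v is released. Let t(y,y′) ≤ ∞ be the first moment of the imaginary run at which y and y′ are equal or P-comparable.

If the real run never releases v, then X_{i+1} = 0. Otherwise it releases v no earlier than t(a,a′), and records a″ ≺ v. This removes from U(v) every y with

$$y\preceq a''\quad\text{and}\quad t(y,a'')\le t(a,a').$$

Take y uniform in U and independent of the witnesses. The second condition holds with probability at least 1/2, by symmetry between the two pairs. It is also symmetric in y and a″, so both conditions hold with probability at least 1/4. ∎

### 3.4 The total cost

Award a credit c(v) whenever v is treated, and also when a narrow step makes v cease to be open. By (2) and Lemma 6, the expected total credit is O(ℓ·OPT). Now condition on the history before a round.

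A narrow round has expected cost O(kℓ²)/Z. By Lemma 5, its expected credit is at least 1/Z.

A wide round has expected cost O(nℓ⁷)/Z. Let k_c count the open v ∈ S with c(v) = c, so that Σ_c k_c ≥ k. If class c is chosen, each untreated element among these has a positive pair that Lemma 3 left uncompared. So the expected credit is at least

$$\sum_c\frac1{cZ}\cdot c\Big(k_c-\frac k{4\ell}\Big)\ge\frac k{2Z}.$$

In both cases the expected cost is O(√n ℓ⁷) times the expected credit. Summing over the rounds shows that the algorithm terminates almost surely, with expected cost at most MB, where M = O(√n ℓ⁸).

It remains to remove the assumption that B is known. First compare all free pairs. If this does not sort V, then OPT is at least the smallest positive price p₀. Run the algorithm afresh for B = p₀, 2p₀, 4p₀, …, aborting each run before its cost, including fees, exceeds 4MB.

Once B ≥ OPT, each run is aborted with probability at most 1/4. The expected total cost is therefore O(M·OPT). The output is always correct, since every recorded relation is true. ∎

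## 4. The hard instance

Here is the idea. The minimum is the first element of one of Λ chains, called lanes, and testing a lane directly costs Λ. The other lanes lie in the middle of the order. Cheap comparisons could establish this, but the right partners for those comparisons are hidden by random permutations.

The permutations are stored in the positions at which other chains are interrupted. These positions are set over about log Λ levels, each of which doubles the number of secrets and halves the price. The end of the order mirrors the beginning, so working backwards does not help.

### 4.1 Random data

Let h ≥ 4, Λ = 2^{h+5} and N = hΛ.

A *component* with parameters (m,F) has m *slots*, m *groups* and F *colours*. Its *size* is L = mF. A *triple* (a,j,f) consists of a slot, a group and a colour. A *matching* is a set of m triples that uses each slot and each group exactly once. We use:

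- the *levels* s = 0,…,h−1, with m = 2^s and F = F_s = Λ/2^s ≥ 64, so that L = Λ;
- four *terminal* components A₀, A₁, B₀, B₁, with m = N and F = 1, so that L = N.

In each component, independently choose a uniformly random matching. Its triples are called *true*.

Assign to each slot of level s < h−1 two *child* groups of level s+1. Assign to each slot of level h−1 exactly 256h terminal child groups. This assignment is fixed, and every group outside level 0 has exactly one parent slot.

For each group j and colour f of a level there is a *lane* Z_{j,f}. It is *active* if some triple (a,j,f) is true. There are N lanes in all, and we also number them Z₁,…,Z_N. Each lane Z_b has an independent uniform bit ξ_b.

### 4.2 Elements

A *chain indexed by* an ordered set I has two consecutive elements X[y]⁻, X[y]⁺ for each y ∈ I, in the order of I. *Cutting it at y* splits it into X^↓, which ends at X[y]⁻, and X^↑, which starts at X[y]⁺.

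The set V consists of the following disjoint chains and single elements.

- Each group j outside level 0 has four chains G_j, Q_j, G′_j, Q′_j. They are indexed by the (slot, colour) pairs of its component, in lexicographic order. All four are cut at (a,f), where (a,j,f) is true.
- Each slot a of the levels 1,…,h−1 has a chain D_a indexed by the colours. It is cut at f, where (a,j,f) is true.
- Each lane is a chain with one segment for each slot a of its level, in slot order. If a has g children, its segment is z_{a,0},…,z_{a,g}, z′_{a,1},…,z′_{a,g+1}.
- There are separators t₀,…,t_N.

The terminal chains have 32N² elements in total, and there are O(N²) other elements. So |V| = Θ(N²).

### 4.3 The order

Let (a,j,f) be a true triple of a level, and let c₁,…,c_g be the children of a. Split the lane Z = Z_{j,f} as

$$Z^{\downarrow}\;z_{a,1}\cdots z_{a,g}\;z'_{a,1}\cdots z'_{a,g}\;Z^{\uparrow}.$$

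Thus Z^↓ ends at z_{a,0} and Z^↑ starts at z′_{a,g+1}. Define the *opening* and *closing blocks* of a, where products denote concatenation:

$$O_a=D_a^{\downarrow}\,Q_j^{\uparrow}\,Z^{\downarrow}\prod_{i=1}^g\Big(G_{c_i}^{\downarrow}\;z_{a,i}\;Q_{c_i}^{\downarrow}\;G_{c_i}^{\uparrow}\Big),$$

$$C_a=\prod_{i=1}^g\Big(G_{c_i}'^{\downarrow}\;Q_{c_i}'^{\uparrow}\;z'_{a,i}\;G_{c_i}'^{\uparrow}\Big)\;Z^{\uparrow}\,Q_j'^{\downarrow}\,D_a^{\uparrow}.$$

At level 0 there are no chains D_a, Q_j, Q′_j, and we omit their pieces.

For a terminal component X and b ∈ [N], put R_b(X) = Q_j^↑ Q′_j^↓, where (b,j,1) is true in X. With ξ = ξ_b, the b-th *middle block* is

$$M_b=R_b(B_{1-\xi})\;R_b(A_\xi)\;[Z_b]\;R_b(B_\xi)\;R_b(A_{1-\xi}).$$

Here [Z_b] is the whole lane if it is inactive, and is empty otherwise.

The hidden order consists of:

1. the opening blocks of levels 0, 1, …, h−1;
2. the sequence t₀ M₁ t₁ ⋯ M_N t_N;
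3. the closing blocks of levels h−1, …, 1, 0.

Within a level, both the opening and the closing blocks appear in increasing slot order. Every element appears once, and every chain appears in its own order. The minimum is the first element of the active lane of level 0.

### 4.4 Prices

A pair is *fixed* if its order is the same for all values of the random data. Fixed pairs have price 0.

Every non-fixed pair in the table below has as its price the parameter F of the component containing the triple named in its row. In rows 4–6 this price is 1. All remaining pairs have price ∞.

For a terminal group j, write e_{j,b} = Q_j[b,1]⁺ and o_{j,b} = Q′_j[b,1]⁻. In row 3, c is any child of a, and the z-elements belong to the lane Z_{j,f}.

| Row | Pairs (u,v) | When u ≺ v |
|---|---|---|
| 1 | (Q_j[a,f]⁻, G_j[a,f]⁺); (G′_j[a,f]⁻, Q′_j[a,f]⁺) | iff (a,j,f) is true |
| 2 | (D_a[f]⁻, Q_j[a,f]⁺); (Q′_j[a,f]⁻, D_a[f]⁺) | iff (a,j,f) is true |
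| 3 | u = z_{a,i}, with v in G_c or first in Q_c; v = z′_{a,i}, with u in G′_c or last in Q′_c | only if (a,j,f) is true |
| 4 | (t_{b−1}, e_{j,b}); (o_{j,b}, t_b) | iff (b,j,1) is true |
| 5 | (o_{j,b}, e_{j′,b}) | only if (b,j,1) and (b,j′,1) are true |
| 6 | (o_{j,b}, first of Z_b) for j in Aᵢ; (last of Z_b, e_{j,b}) for j in Bᵢ | iff (b,j,1) is true, Z_b is inactive and ξ_b = i |

**Lemma 7.** The last column of the table is correct, and OPT = O(N) for every outcome.

**Proof.** *Row 1.* The pieces appear in the orders G_j^↓, Q_j^↓, G_j^↑, Q_j^↑ and Q′_j^↓, G′_j^↓, Q′_j^↑, G′_j^↑. In both cases u ≺ v holds exactly when u is in a lower piece and v is in an upper piece. This says that the cut is at (a,f).

*Row 2.* If (a,j,f) is true, then u immediately precedes v. Otherwise let (a′,j,f′) be the true triple of j. For the first pair, v ≺ u in each possible case:

- If (a′,f′) > (a,f), then v ∈ Q_j^↓, which precedes all of D_a.
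- If a′ < a, then Q_j ends in O_{a′}, before D_a begins.
- If a′ = a and f′ < f, then u ∈ D_a^↑, which follows all of Q_j.

The same holds for the second pair:

- If (a′,f′) < (a,f), then u ∈ Q′_j^↑, which follows all of D_a.
- If a′ > a, then Q′_j begins in C_{a′}, after D_a ends.
- If a′ = a and f′ > f, then v ∈ D_a^↓, which precedes all of Q′_j.

*Row 3.* The element outside the lane lies in O_a for the first kind of pair, and in C_a for the second. Suppose (a,j,f) is not true. Then segment a of Z_{j,f} lies in a middle block, in O_{a′} with a′ > a, or in C_{a′} with a′ < a. In every case it lies after O_a and before C_a.

*Rows 4–6.* Let b′ be the true slot of j. If b′ > b, then e_{j,b} is in an opening block and o_{j,b} is in M_{b′}. If b′ < b, then e_{j,b} is in M_{b′} and o_{j,b} is in a closing block. In both cases e_{j,b} ≺ t_{b−1} and t_b ≺ o_{j,b}.

If b′ = b, these two elements are the first and last elements of one of the four runs R_b(X) in M_b. The lane Z_b lies in M_b if it is inactive. If it is active, it starts in an opening block and ends in a closing block. The three rows now follow from the definition of M_b.

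*The value of OPT.* Consecutive elements of the same chain form a fixed pair. Inspecting the blocks shows that every other consecutive pair is in the table or is of one of the following fixed kinds:

- the last element of Q_j, then the first of a lane of group j (or of Q′_j, if j is terminal);
- the last element of a lane of group j, then the first of Q′_j;
- t_N or the last element of a G-, G′- or D-chain, then t₀ or the first element of such a chain. These elements always lie in the same blocks, in the same relative order.

A slot of level s with g children therefore contributes O(gF_s) to OPT. This totals O(Λ) for each level s < h−1, and O(N) for level h−1. Each middle block contributes O(1). ∎

## 5. Proof of Theorem 2

Put ε = 2^{−27}/h and Γ = 2^{−27}εΛ². We show that a deterministic algorithm that never spends more than Γ finds the minimum with probability at most 1/8.

### 5.1 A more generous oracle

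A *test* names a triple and learns whether it is true. Its price is the parameter F of its component.

The oracle also *reveals* certain true triples for free. A slot or group is *live* until its true triple is revealed. A triple is live if its slot and its group are both live. Tests of other triples have known answers, so we omit them.

**(R1)** A successful test reveals its triple. Once a live slot or group has occurred in L/32 failed tests, its true triple is revealed.

**(R2)** When a triple with slot b in Aᵢ or Bᵢ is revealed, the lane Z_b is *touched*.

- At its first touch, the oracle says whether the event "Z_b is inactive and ξ_b = i" holds.
- At its second touch, the oracle discloses ξ_b and whether Z_b is active. If it is active, its true triple is revealed, unless this has already happened.
- After any touch, if the group of Z_b is live and the lanes of that group have received F_s/32 touches in total, where s is its level, then its true triple is revealed.

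**(R3)** After a triple with slot a in a level is revealed, the true triples of the live children of a are revealed.

Reveals occur one at a time, in an order given by a fixed rule, and (R2) is applied immediately after each terminal reveal. All pending reveals are completed before the next test.

Each comparison of finite price can be simulated by at most two tests of the same price. For rows 1, 2 and 4 this is immediate. In row 3, a successful test leads to the children's cuts being revealed, and these determine the answer. In row 5, two successful tests disclose ξ_b. In row 6, a successful test discloses the required event. So the algorithm is simulated by tests of total price at most 2Γ.

Reveals under (R3) are *inherited*, and all others are *primary*. Give a triple of level s weight 2^{−s}, and a terminal triple weight 1/(4N). Let W be the total weight of the primary reveals. **We halt the experiment as soon as W > ε.**

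A true triple of level s has 2^{s′−s} descendants in each level s′ ≥ s, and 4N·2^{−s} terminal descendants. Hence, before halting:

$$\text{at most }\varepsilon2^s\text{ triples of level }s\text{ and at most }4\varepsilon N\text{ terminal triples are revealed.}\tag{3}$$

In particular, the true triple of level 0 is not revealed.

### 5.2 Live triples remain unlikely

**Lemma 8.** At any moment before halting, conditionally on everything disclosed so far, a live triple in a component of size L is true with probability at most 32/L.

**Proof.** Count each bit ξ_b as part of the data of the level containing Z_b. Every observation then concerns the data of a single component, and is selected on the basis of earlier observations. So the components remain conditionally independent.

Fix a component and sum out its bits. The unrevealed part of its matching then has probability proportional to the product, over its triples, of the following factors ω:

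- ω = 0 if the triple has failed a test, or its lane has been disclosed to be inactive;
- otherwise, ω = 2 if its lane has been touched exactly once, necessarily with the answer "no";
- otherwise, ω = 1.

The factor 2 arises because the answer "no" has probability 1 for an active lane and 1/2 for an inactive one. In a terminal component only failed tests matter.

Each live slot or group lies in at most L/16 live triples with ω = 0. Failed tests account for at most L/32 of them. For a group, touched lanes account for at most m·F/32 = L/32. For a slot, they account for at most 4εN ≤ Λ/32, by (3).

Let m′ be the number of live slots. By (3), m′ ≥ m/2. If m′ = 1, then F ≥ L/2, so at least 7L/16 live triples have ω > 0. Each then has probability at most 32/(7L).

Suppose m′ ≥ 2, and consider a matching of positive probability that contains the given triple (a,j,f). Choose another of its unrevealed triples (a′,j′,f′) and two colours f₁, f₂. Replace the two triples by (a,j′,f₁) and (a′,j,f₂). The number of choices for which both new triples have ω > 0 is at least

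$$(m'-1)F^2-2F\cdot L/16\ \ge\ FL/8 .$$

Each resulting matching has at least a quarter of the probability of the original. It arises at most F times in this way, because it determines everything except f′. Hence Pr[(a,j,f) is true]·FL/32 ≤ F. ∎

### 5.3 The experiment rarely halts

**Lemma 9.** At the end of the experiment, 𝔼W ≤ 2²²(Γ/Λ² + hε²) = ε/16.

**Proof.** *Reveals under (R1).* Suppose a component receives q tests. By Lemma 8, the expected number of successes is at most 32·𝔼q/L. Failed tests force at most 64q/L further reveals.

Each triple has weight at most F/L, and L ≥ Λ. So (R1) contributes at most 192Γ/Λ² to 𝔼W. Likewise, the expected number of primary terminal reveals is at most 192Γ/N.

*Reveals under (R2).* Consider a lane Z_b of group j and level s. Let u_j be the number of touches that the lanes of j have received so far. If Z_b is touched next, charge that touch

$$\chi(b)=\frac{32}{\Lambda}\,\mathbf 1[Z_b\text{ was touched before}]+\frac{4096\,u_j}{F_s\Lambda}\,\mathbf 1[u_j<F_s/32].$$

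These charges cover the weight revealed under (R2), in expectation:

- By Lemma 8, a second touch finds the lane active with an unrevealed triple with probability at most 2^s·32/Λ. That triple has weight 2^{−s}, so the first term covers it.
- If a group reaches r = F_s/32 ≥ 2 touches, its successive values of u_j sum to r(r−1)/2 ≥ F_s²/4096. Its second terms therefore total at least F_s/Λ = 2^{−s}.

At every moment before halting, χ(b) ≤ 160/Λ. Each group of level s has F_s lanes, and by (3) there have been at most 4εN touches. So

$$\sum_{b=1}^N\chi(b)\le\frac{4128}{\Lambda}\cdot4\varepsilon N. \tag{4}$$

The touches caused by primary terminal reveals have expected total charge at most (192Γ/N)(160/Λ) ≤ 30720Γ/Λ².

In an inherited terminal reveal, the group is determined by the history. By Lemma 8, its slot equals any given b with probability at most 32/N. By (4), the expected charge is at most 32·4128·4ε/Λ. There are at most 4εN such reveals, so their expected total charge is at most 32·4128·16·hε² ≤ 2²²hε².

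Adding the three contributions proves the lemma. ∎

### 5.4 Conclusion

By Markov's inequality, the experiment halts with probability at most 1/16. If it does not halt, the simulation runs to completion and level 0 is still live. Naming the minimum amounts to naming the true triple of level 0. By Lemma 8, this succeeds with conditional probability at most 32/Λ ≤ 1/16. The overall success probability is thus at most 1/8.

By fixing the random bits, the same bound holds for randomized algorithms that never spend more than Γ. So an algorithm that succeeds with probability at least 1/2 must spend more than Γ with probability at least 3/8. Its expected cost is

$$\Omega(\Gamma)=\Omega(\Lambda^2/h)=\Omega(N^2/h^3),$$

while OPT = O(N) by Lemma 7.

Given n, take the largest h for which the construction has at most n elements. Add the remaining elements at the top in a fixed order, with free comparisons. Then N = Θ(√n) and h = Θ(log n), which proves Theorem 2. ∎

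## 6. Remarks

Theorem 2 does not need zero or infinite prices. Replacing 0 by 1/n raises OPT by at most 1. Replacing ∞ by n keeps those comparisons beyond the budget Γ.

The hard instance is covered by O(N) chains that are known in advance. So the linear dependence on w in the O(w·polylog n) bound of [4] cannot be improved to w^{1−δ} for any δ > 0.

Two questions remain open here. The deterministic ratio lies between Ω(√n/log³ n) and O(n). Also, Lemma 3 searches over all orders of the pivots, so Theorem 1 bounds the comparison cost but does not give polynomial running time.
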